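\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\Cl}{\mathcal C}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Dc}{\mathcal D}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Tree}{\operatorname{Tree}}
\newcommand{\ngl}{j^{-\infty}}

\title{The critical Ising model in dimension four:\\
two-point asymptotics and convergence to the free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the critical two-point function of the nearest-neighbour Ising model on $\Z^4$ is asymptotic to $A\|x\|^{-2}$, with $A>0$. Together with the triviality theorem of Aizenman and Duminil-Copin, this shows that the critical spin field converges to the massless Gaussian free field, with no logarithmic correction to its normalisation. In dimension four, such results were previously available only at weak coupling. The proof uses an exact flow in which mass is generated by deleting clusters of a double random current. Its ingredients are stability estimates derived from the Lee--Yang theorem, a screening estimate which locates the range of the massive propagator, and a second-order bound on the fluctuations of the flow.
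\end{abstract}

\section{Introduction}

This paper determines the large-distance behaviour of the critical nearest-neighbour Ising model in its upper critical dimension $d=4$. The renormalisation group predicts that the effective coupling at distance $L$ is of order $1/\log L$, and that the field strength changes at a rate given by the square of this coupling. The square is summable over scales. The two-point function should therefore decay exactly like the Green function of the Laplacian, and the scaling limit should be the free field. We prove both statements.

At weak coupling the prediction is a theorem. The one-component $\varphi^4$ model was treated in \cite{GK,FMRS}. The method of Brydges and Slade, whose nonperturbative core is the stability analysis of \cite{BS4} and the single step of \cite{BS5}, gives $\|x\|^{-2}$ decay for the weakly self-avoiding walk \cite{BBS} and for the $n$-component $|\varphi|^4$ model \cite{ST}. All these proofs start close to the Gaussian fixed point. The Ising model is the infinite-coupling limit of the $\varphi^4$ model and lies outside their scope.

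Less is known without a small parameter. Scaling limits are Gaussian for $d>4$ by \cite{A82,F82}. Aizenman and Duminil-Copin \cite{ADC} extended this to $d=4$, and left the covariance of the limit undetermined. The best published bounds at criticality in $d=4$ are
\[
 \frac{c}{\|x\|^2\log\|x\|}\le\langle\sigma_0\sigma_x\rangle_{\beta_c}\le\frac{C}{\|x\|^2}.
\]
The upper bound is the infrared bound \cite{FSS}, and the lower bound is due to Duminil-Copin and Panis \cite{DCP}; see \cite{Panis} for a recent account. The lace expansion gives exact asymptotics in high dimensions \cite{Sakai}. Rotation invariance of two-point functions in dimension three has recently been derived from reflection positivity \cite{Qiu}, without determination of the decay rate.

Our approach has two characteristic features: (i) the flow takes values in ferromagnets on subgraphs of $\Z^4$, so correlation inequalities apply at every stage, and (ii) there is no large-field analysis, since stability follows from the Lee--Yang theorem and the monotonicity of Ursell functions \cite{CJN}. The only small parameter we import is the improved tree diagram bound of \cite{ADC}.

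Several ideas have antecedents. The Riccati equation obeyed by our flow is that of Eldan's stochastic localisation \cite{Eldan} and of the Polchinski flow \cite{BBD}. Conditioning on random-current clusters is used as in \cite{A82,AG,AF}. The capacity estimate of Section~\ref{sec:second} adapts the last-exit arguments of Lawler \cite{Lawler} for random walks in four dimensions. The final summation over scales is a Campanato iteration. We do not obtain the logarithmic exponent of the susceptibility, and we treat only the Ising model at its critical point.

The rest of this section contains definitions and an informal overview. The results are stated in Section~\ref{sec:main}, and are proved in Sections~\ref{sec:known}--\ref{sec:final}. Appendix~\ref{app} bounds a diagram.

\subsection{Object of study}

\subsubsection{The model}

We write $|x|$ for the supremum norm, $\|x\|$ for the Euclidean norm, and $B_r(w)=\{x\in\Z^4:|x-w|\le r\}$, with $B_r=B_r(0)$. For a kernel $K$ we write $K(x,g)=\sum_yK(x,y)g(y)$ and $K(f,g)=\sum_xf(x)K(x,g)$. In such expressions a set stands for its indicator function.

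Let $G_\beta(x,y)=G_\beta(x-y)=\langle\sigma_x\sigma_y\rangle_\beta$ be the two-point function of the nearest-neighbour Ising model on $\Z^4$ with free boundary conditions, and let $G=G_{\beta_c}$. Then $G_\beta\uparrow G$ as $\beta\uparrow\beta_c$. For $r\ge1$, define
\begin{equation}
 \chi_r=G(0,B_r),\qquad Z_r=\frac{\chi_r}{r^2},\qquad
 \bar G(x)=\frac{\chi_{|x|\vee1}}{(|x|\vee1)^4}.
\end{equation}
The quantity $Z_r$ is the field strength at scale $r$. We also write $\bar G(x,y)=\bar G(x-y)$.

\subsubsection{Environments and random currents}

An \emph{environment} $D$ consists of a subset of $\Z^4$ and couplings $J_e\ge0$ on its nearest-neighbour edges, with $\sup_eJ_e<\beta_c$. Spins outside the subset are set equal to zero. We write $G_D$ and $U^D_{2k}$ for the two-point function and the Ursell functions. Deletion of a set $W$ of vertices or edges gives the environment $D\setminus W$, and we set
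\[
 \nabla_W=G_D-G_{D\setminus W}\ge0 .
\]
Environments are subcritical, so the sums below converge and finite-volume identities pass to the limit. No constant depends on the environment.

Let $\bP_D^{A,B}$ be the law of a pair of independent random currents on $D$ with source sets $A,B$; see \cite[Section~3]{ADC}. Let $\bP_D=\bP_D^{\emptyset,\emptyset}$. Let $\Cl(w)$ be the vertex set of the cluster of $w$ in the sum of the two currents; it is empty if $w\notin D$. We abbreviate $\nabla_w=\nabla_{\Cl(w)}$.

\subsubsection{Sprinkling}

Sample a pair of currents from $\bP_D$, and independently attach a rate-one Poisson clock to each site. To \emph{sprinkle $\Sigma\subset\Z^4$ at intensity $s$} means to delete from $D$ every cluster that contains a site of $\Sigma$ whose clock has rung by time $s$. We denote the resulting environment by $D_s$, and set
\[
 A_s=G_{D_s}.
\]
Let $\Fc_s$ be generated by the rings in $\Sigma$ up to time $s$ and by the deleted clusters. Conditionally on $\Fc_s$, the remaining currents have law $\bP_{D_s}$. Thus $D_s$ is a Markov process in which, for each $w\in\Sigma$ and at rate one, a cluster $\Cl(w)$ with law $\bP_{D_s}$ is deleted. We also use intensities that vary in space. By Griffiths' inequality, $A_s(x,y)$ decreases pathwise when any intensity is increased. Probabilities and expectations for sprinkling are written $\mathbb P$ and $\Ex$.

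The basic fact, proved in Lemma~\ref{lem:id}, is that
\begin{equation}\label{flow}
 A_s+\int_0^sA_r1_\Sigma A_r\,dr\quad\text{is a martingale,}
\end{equation}
where products are products of kernels.

\subsection{Overview of results}

\subsubsection{Fluctuations and the field strength}

Take $\Sigma=\Z^4$ and $J_e\equiv\beta$, and write $\bar A_s=\Ex A_s$ and $Y_s=A_s-\bar A_s$. By \eqref{flow},
\begin{equation}\label{riccati}
 \partial_s\bar A_s=-\bar A_s^2-\Ex Y_s^2 .
\end{equation}
Without the last term the solution would be $(G_\beta^{-1}+s)^{-1}$, so sprinkling adds a mass. Suppose that $\bar A_s$ has no long tail. Its Fourier transform is then smooth, and \eqref{riccati} shows that $1/\hat G_\beta$ is smooth up to an error measured by $\Ex Y^2$. This error is of second order in the effective coupling. It remains to control the tail and to estimate the fluctuation.

\subsubsection{The problem of thin clusters}

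The natural range of $\bar A_s$ is the scale $r$ at which $s\chi_r\approx1$. Comparison with a diluted Ising model bounds the range only by $r$ times a power of $\log r$, and this loss exceeds all that can be gained from the coupling. The obstruction is the possibility of long clusters with too few sites to be hit by the sprinkling.

We remove it with a second martingale. If $\partial_rg_r=1_\Sigma A_rg_r$, then $A_rg_r$ is a martingale, by \eqref{flow}. The stability estimates show that $g_r$ grows essentially linearly in $r$. A lower bound on $g_r$ is an upper bound on the mean of $A_r$, and this reduces the loss to $(\log r)^\delta$ for any $\delta>0$.

\subsubsection{Capacity}

Screening implies a Harnack inequality, and it implies that clusters have nearly their typical size at most scales. A last-exit argument then shows that the deletion of a large cluster has an effect smaller than the tree diagram bound by a factor $(\log r)^{-4/5}$. The square of this factor is summable over dyadic $r$.

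\subsection{Parameters and domains}\label{sec:par}

Throughout, $j$ is a large parameter, comparable to the logarithm of the scale under study. We set
\[
 H=\exp\big((\log j)^{3/2}\big).
\]
A quantity is \emph{negligible}, written $\ngl$, if it is $O(j^{-N})$ for every $N$. An event holds \emph{with high probability} (w.h.p.) if its complement has negligible probability. Note that $H^{-1}$ is negligible, and so is $H^Ce^{-j^c}$. Constants $c,C$ may depend on the fixed parameters $K_0,\delta,\kappa$ introduced below.

Let $c_*\in(0,1]$ be the exponent in the improved tree diagram bound \eqref{ADC}, and fix
\[
 \alpha=c_*/30 .
\]

\begin{defn}
Fix $K_0$. A scale $R$ with $j/2\le\log R\le2j$ is \emph{regular} if $Z_{R/H^2}\le K_0Z_{R\log j}$.
\end{defn}

Given a regular scale $R$ and a centre $w$, we write $Z=Z_R$, $U=B_{50R}(w)$ and $r_*=R/H$.

\begin{defn}
Let $\kappa>0$ and $r\le R$. An environment $D$ is \emph{$\kappa$-good up to scale $r$} if
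\begin{align}
 (G-G_D)(Q,Q)&\le j^{-\kappa}\chi_{\rho}\,\rho^4
 \quad\text{for all cubes $Q\subset U$ of side $\rho\in[r_*,20r]$},\label{G1}\\
 \sum_{z\in U}(G-G_D)(z,B_{r_*}(z))&\le j^{-\kappa}H^{-1}\chi_{r_*}|U| .\label{G2}
\end{align}
It is \emph{good at $(w,R)$} if it is $\alpha$-good up to scale $R$. Its \emph{exceptional set} is
\[
 X(D)=\{z\in U:(G-G_D)(z,B_{r_*}(z))>\tfrac12\chi_{r_*}\}.
\]
\end{defn}

By \eqref{G2}, $|X(D)|\le H^{-1}|U|$. The left-hand side of \eqref{G1} increases with $Q$. So, at the cost of a constant factor, it suffices to check \eqref{G1} on a fixed family of at most $H^C$ cubes.

\section{Main results}\label{sec:main}

\subsection{Two-point function and scaling limit}

\begin{theorem}\label{thm:main}
For the nearest-neighbour Ising model on $\Z^4$ there is a constant $A\in(0,\infty)$ such that
\[
 \langle\sigma_0\sigma_x\rangle_{\beta_c}=\frac{A}{\|x\|^2}\,(1+o(1))\qquad(\|x\|\to\infty).
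\]
\end{theorem}

\begin{theorem}\label{thm:gff}
At $\beta_c$, as $L\to\infty$, the random variables $L^{-3}\sum_xf(x/L)\sigma_x$, with $f\in C_c(\R^4)$, converge in finite-dimensional distributions to the centred Gaussian field with covariance
\[
 A\iint\frac{f(x)f'(y)}{\|x-y\|^2}\,dx\,dy .
\]
This field is $2\pi\sqrt A$ times the massless Gaussian free field on $\R^4$.
\end{theorem}

The theorems follow from the next three propositions.

\subsection{Stability estimates}

\begin{prop}\label{prop:stab}
Let $R$ be regular, let $\Sigma\subset U$, and let $B\subset U$ be a cube of side $\rho\ge r_*$. Starting from any environment at time $s$, sprinkle $\Sigma$ during $[s,s+\tau]$, where $\tau\chi_\rho\le j^\alpha$. Let $E\subset B\cap\Sigma$, let $0\le f\le1_B/\chi_\rho$, and let $\bar m\le C$ satisfy $Gf+j^{-\alpha}\le\bar m$ pointwise. Define
\[
 g_r=f+\int_s^r1_E\min\{m_u,\bar m\}\,du,\qquad m_r=A_rg_r ,
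\]
and define $e_r$ by
\begin{equation}\label{edef}
 m_r=m_s+e_r-\int_s^rA_u1_{\Sigma\setminus E}\,m_u\,du .
\end{equation}
Then:

\noindent(i) for each $x\in B$, w.h.p.\ $\sup_re_r(x)\le j^{-\alpha}$;

\noindent(ii) w.h.p.\ $\sup_r\rho^{-4}\sum_{x\in B}|e_r(x)|\le j^{-\alpha}$.
\end{prop}

\subsection{Screening}

\begin{prop}\label{prop:screen}
Let $\delta>0$, let $R$ be regular, and let $D$ be good at $(w,R)$. If $B_R(w)$ is sprinkled at intensity at least $j^\delta/\chi_R$, then the resulting kernel $A$ obeys
\begin{equation}\label{screen}
 \Ex A(w,y)\le\ngl\,\bar G(w,y)\qquad(|y-w|\ge2R).
\end{equation}
Consequently, for the same $y$,
\begin{equation}\label{UH}
 G_D(w,y)\le\bar G(w,y)\Big(Cj^\delta\,\frac{G_D(w,B_R(w))}{\chi_R}+\ngl\Big).
\end{equation}
\end{prop}

\subsection{Second-order bound on the fluctuations}

Sprinkle all of $\Z^4$ in the homogeneous environment $J_e\equiv\beta<\beta_c$. The quadratic variation of $A_s$ per site has mean rate
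\[
 \Qc(s)=\Ex\,\bE_{D_s}\sum_{x,y}\nabla_0(x,y)^2 .
\]

\begin{prop}\label{prop:second}
Let $t>0$ be small, let $j=\log t^{-1/2}$, and suppose that $0<\beta_c-\beta\le t$. Then
\[
 \int_0^t\Qc(s)\,ds\le Cj^{-1/2}Z_\ell^2,\qquad\ell=t^{-1/2}j^{-11}.
\]
\end{prop}

\section{Known estimates and basic identities}\label{sec:known}

\subsection{Results taken from the literature}

\paragraph{The two-point function.}
The Messager--Miracle-Sol\'e inequalities give $G(y)\le G(x)$ when $|y|\ge4|x|$. We combine them with the infrared bound, the sliding-scale infrared bound \cite[Section~5]{ADC}, and the lower bound of \cite{DCP}. This gives, for $r'\ge r\ge1$,
\begin{equation}\label{Zb}
 \frac{c}{\log2r}\le Z_r\le C,\qquad Z_{r'}\le CZ_r,\qquad G(x)\le C\bar G(x)\le\frac{C}{(1+|x|)^2}.
\end{equation}
In particular $\bar G(x)\asymp\bar G(y)$ when $|x|\asymp|y|$. For a cube $Q$ of side $r$,
\begin{equation}\label{pot}
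 G(z,Q)\le C\chi_r\big(1+\operatorname{dist}(z,Q)/r\big)^{-2}.
\end{equation}

If $R$ is regular and $R/H^2\le r\le200R$, then
\begin{equation}\label{reg}
 \chi_r\asymp Zr^2,\qquad\min_{|x|\le r}G(x)\ge\frac{cZ}{r^2},\qquad
 G(z,F)\le CZ\big(|F|^{1/2}+R^2H^{-4}\big)
\end{equation}
for every $z$ and every set $F$. For the second bound, compare $G(x)$ with the average of $G$ over $4r\le|y|\le Mr$, with $M$ a large constant. For the third, split $F$ at distance $|F|^{1/4}\vee(R/H^2)$ from $z$.

Regular scales are plentiful. Take $K_0$ larger than $e$ times the constant in $Z_{r'}\le CZ_r$. By \eqref{Zb},
\begin{equation}\label{pigeon}
 \text{among disjoint intervals $[r,r']\subset[1,e^{3j}]$, at most $C\log j$ have $Z_r>K_0Z_{r'}$.}
\end{equation}

\paragraph{Subcritical decay.}
For small $\varepsilon=\beta_c-\beta>0$,
\begin{equation}\label{decay}
 G_\beta(x)\le C\exp\big(-c|x|\sqrt\varepsilon/\log\varepsilon^{-1}\big).
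\end{equation}
Indeed, by \cite{DCP}, $G_\beta(x)\le Ce^{-c|x|/L(\beta)}$ with $L(\beta)$ the sharp length, and the susceptibility is at least $cL(\beta)^2/\log L(\beta)$. By \cite{AG}, it is at most $C\varepsilon^{-1}\log\varepsilon^{-1}$.

\paragraph{Fourier transform.}
The following facts are proved in \cite[Section~5]{ADC} for $\beta<\beta_c$. On $[0,\pi]$ the function $k\mapsto\hat G_\beta(ke_1)$ decreases and $k^2\hat G_\beta(ke_1)$ increases. For small $p$, $\hat G_\beta(p)\ge\hat G_\beta(\|p\|_1e_1)-C$, and for all $p$, $\hat G_\beta(p)\le\hat G_\beta(|p|e_1)$. Integration against the Fej\'er kernel of order $r$ gives $cG_\beta(0,B_{r/2})\le\hat G_\beta(4e_1/r)$. Hence, for large $r$ and for $\beta$ close enough to $\beta_c$,
\begin{equation}\label{fourier}
 \hat G_\beta(p)\ge c\chi_r\qquad(|p|\le1/r).
\end{equation}

\paragraph{Ursell functions.}
Camia, Jiang and Newman \cite{CJN} proved that $(-1)^{k-1}U_{2k}$ is nonnegative and increasing in each coupling. Thus $|U_4^D|\le|U_4^{\beta_c}|$. Let $\Tree(x_1,\dots,x_4)=\sum_v\prod_iG(v,x_i)$. By \cite[Theorem~1.3]{ADC}, if the four points have mutual distances greater than $\ell$, then
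\begin{equation}\label{ADC}
 |U_4^{\beta_c}|\le C\Big(\sum_{|x|\le\ell}G(x)^2\Big)^{-c_*}\Tree .
\end{equation}
By the Cauchy--Schwarz inequality on dyadic shells and Young's inequality, the sum in \eqref{ADC} is at least $c\sum_{2^k\le\ell}Z_{2^k}^2$. With \eqref{Zb}, for $j/4\le\log r\le4j$ this gives
\begin{equation}\label{small}
 |U_4^D|\le Cj^{-30\alpha}Z_r^{-2}\,\Tree\qquad\text{at mutual distances greater than $\sqrt r$.}
\end{equation}

\paragraph{Backbones.}
We use the backbone expansion of \cite{A82,AF}. The backbone of a current with sources $y,x$ is a path $\gamma$ from $y$, stopped when it first reaches $x$. Its exploration reveals a set $\bar\gamma$ of edges, each incident to a vertex of $\gamma$. The weights obey $G_D(y,x)=\sum_{\gamma:y\to x}\wt_D(\gamma)$ and $\wt_D(\gamma\circ\gamma')=\wt_D(\gamma)\wt_{D\setminus\bar\gamma}(\gamma')$. Also, $\wt_D(\gamma)\le\wt_{D\setminus W}(\gamma)$ if $\gamma$ avoids $W$.

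For a vertex set $W$, let $\Gamma_y(W)$ be the set of backbones from $y$ stopped on first hitting $W$, and let $w_\gamma$ be the endpoint of $\gamma$. The above properties give
\begin{align}
 \nabla_W(x,y)&\le\sum_{\gamma\in\Gamma_y(W)}\wt_D(\gamma)\,G_{D\setminus\bar\gamma}(w_\gamma,x),\label{bb1}\\
 G_D(z,y)&=\sum_{\gamma\in\Gamma_y(W)}\wt_D(\gamma)\,G_{D\setminus\bar\gamma}(w_\gamma,z)\qquad(z\in W).\label{bb2}
\end{align}

\subsection{Identities for the flow}

\begin{lemma}\label{lem:id}
In any environment, \eqref{flow} holds, and
\begin{align}
 \bE_D\nabla_w(x,y)&=G_D(x,w)G_D(w,y),\label{mean}\\
 \nabla_W(x,y)&\le\textstyle\sum_{w\in W}G_D(x,w)G_D(w,y)\qquad(W\subset\Z^4),\label{SL}\\
 \bP_D(w,z\in\Cl(0))&\le2G_D(0,w)G_D(w,z)G_D(z,0),\label{tri}\\
 \bE_D[\nabla_w(x,y);\,w'\in\Cl(w)]&\le G_D(w,w')\,|U_4^D(w,w',x,y)|.\label{two}
\end{align}
Also, $|U_4^D|\le2\Tree$ and $|U_4^D(w,w',x,y)|\le2G(w,w')G(x,y)$.
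\end{lemma}

\begin{proof}
The switching lemma gives $\bP_D(w'\in\Cl(w))=G_D(w,w')^2$ and
\[
 G_D(x,y)\,\bP_D^{xy,\emptyset}(w\in\Cl(x))=G_D(x,w)G_D(w,y).
\]
Conditioning on $\Cl(w)$ gives, for any $F$,
\begin{equation}\label{cond}
 \bE_D\big[G_{D\setminus\Cl(w)}(x,y)F(\Cl(w))\big]=G_D(x,y)\,\bE_D^{xy,\emptyset}\big[F(\Cl(w));\,w\notin\Cl(x)\big].
\end{equation}
The choice $F=1$ gives \eqref{mean}. This gives \eqref{flow} for finite $\Sigma$, and the general case follows by dominated convergence. Since $G_{D\setminus\{w\}}\ge\bE_DG_{D\setminus\Cl(w)}$, we obtain \eqref{SL} by deleting the points of $W$ one at a time.

The left-hand side of \eqref{tri} equals $G_D(0,w)^2-\bE_DG_{D\setminus\Cl(z)}(0,w)^2$, so \eqref{tri} follows from \eqref{mean}. By \eqref{cond} and conditioning on $\Cl(x)$, the left-hand side of \eqref{two} equals
\[
 G_D(x,y)\,\bE_D^{xy,\emptyset}\big[G_D(w,w')^2-G_{D\setminus\Cl(x)}(w,w')^2\big].
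\]
Aizenman's formula \cite{A82} can be written as
\[
 |U_4^D(w,w',x,y)|=2G_D(x,y)\,\bE_D^{xy,\emptyset}\nabla_{\Cl(x)}(w,w').
\]
This gives \eqref{two} and, with \eqref{SL}, the last two bounds.
\end{proof}

The next lemma bounds the range of $A_s$, with a polylogarithmic loss.

\begin{lemma}\label{lem:dilute}
(i) If $J_e\equiv\beta$ and $\Sigma=\Z^4$, then $\bar A_s\le G_{\beta e^{-s/4}}$.

\noindent(ii) Let $\Sigma$ be a cubic shell of thickness $h\ge e^{j/4}$ that surrounds $x$ and lies in $B_a(x)$, with $a\le e^{4j}$. If $T\ge j^{12}/h^2$, then in any environment $\Ex A_T(x,y)\le e^{-j^2}\bar G(x,y)$ for $|y-x|\ge2a$.
\end{lemma}

\begin{proof}
Assign each ring to one of the eight incident edges at random. An edge with both ends in $\Sigma$ is then marked with probability $1-e^{-s/4}$, independently of the other edges, and marked edges are absent from $D_s$. The two-point function is concave in each $J_e$ separately, because for $e=uv$ its second derivative is $-2\langle\sigma_u\sigma_v\rangle\langle\sigma_x\sigma_y;\sigma_u\sigma_v\rangle\le0$. By Griffiths' and Jensen's inequalities, $\Ex A_s$ is at most the two-point function of the model in which the couplings inside $\Sigma$ are multiplied by $e^{-s/4}$. This proves (i).

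For (ii), apply \eqref{SL} in that model to the middle surface of $\Sigma$. Then apply the Simon--Lieb inequality \cite{Simon,Lieb} to a cube of radius $h/4$ around each point of the surface. By \eqref{decay}, the result is at most $a^Ce^{-cj^5}\bar G(x,y)$.
\end{proof}

\section{Proof of Proposition~\ref{prop:stab}}

\subsection{Bounds on the jumps}

\begin{lemma}\label{lem:LY}
Let $F$ be a union of at most two cubes of side $r$, with $j/4\le\log r\le4j$. Let $\lambda=j^{10\alpha}$ and $\Delta(W)=\nabla_W(F,F)/(\chi_rr^4)$. In any environment,
\begin{align}
 \bE_D\big[e^{\lambda\Delta(\Cl(w))}-1\big]&\le2\lambda\,G(w,F)^2/(\chi_rr^4),\label{LY1}\\
 \sum_{w\in F}G_D(y,w)\,\bE_D^{yw,\emptyset}e^{\lambda\Delta(\Cl(y))}&\le3\,G(y,F).\label{LY2}
\end{align}
\end{lemma}

\begin{proof}
Let $f=(\lambda/\chi_rr^4)^{1/2}1_F$ and $\Phi_D(z)=\langle e^{z\sum_xf(x)\sigma_x}\rangle_D$. Write $U^D_{2k}(f)$ for $U^D_{2k}$ tested against $f$ in each argument. By \eqref{pot}, $\sum_vG(v,F)^4\le C\chi_r^4r^4$. We apply \eqref{small} to separated quadruples and the last bound of Lemma~\ref{lem:id} to the others. This gives $|U_4^D(f)|\le Cj^{-10\alpha}$.

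By the Lee--Yang theorem \cite{LY}, the zeros of $\Phi_D$ are of the form $\pm i\theta_k$, and $12\sum_k\theta_k^{-4}=|U_4^D(f)|$ by \cite{Newman}. So $\Phi_D$ has no zero in $|z|\le2$, for any $D$. Therefore $\log\Phi_D(i)=-\sum_k|U^D_{2k}(f)|/(2k)!$, and monotonicity of the Ursell functions gives
\begin{equation}\label{ratio}
 \big(\Phi_{D\setminus W}(i)/\Phi_D(i)\big)^2\ge e^{\nabla_W(f,f)}=e^{\lambda\Delta(W)} .
\end{equation}

Let $M_y(z)$ be the magnetisation at $y$ in the external field $zf$. It is odd and meromorphic. The Lee--Yang theorem, applied with an additional field at $y$, shows that $\operatorname{Re}M_y\ge0$ when $\operatorname{Re}z>0$. Hence
\[
 M_y(z)=az+\int_{\theta\ge2}\frac{z}{z^2+\theta^2}\,d\mu(\theta)
\]
with $a\ge0$ and $\mu\ge0$. Since $M_y'(0)=G_D(y,f)$, we obtain $|M_y(i)|^2\le2G(y,f)^2$ and $M_y'(i)\le3G(y,f)$.

For $z>0$, represent the field by a ghost vertex in both currents. By the switching lemma, $M_w(z)^2$ is the probability that $w$ is connected to the ghost. Also, $\langle\sigma_w;\sigma_y\rangle$ is the weight of configurations with sources $w,y$ whose cluster avoids the ghost. Conditioning on the cluster gives
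\begin{align*}
 \bE_D\,\Phi_{D\setminus\Cl(w)}(z)^2&=\Phi_D(z)^2\big(1-M_w(z)^2\big),\\
 \sum_wf(w)G_D(y,w)\,\bE_D^{yw,\emptyset}\Phi_{D\setminus\Cl(y)}(z)^2&=\Phi_D(z)^2M_y'(z).
\end{align*}
Both sides of each identity are entire in $z$. We set $z=i$ and apply \eqref{ratio}.
\end{proof}

By \eqref{LY1} and \eqref{pot}, if $F\subset U$ is a cube of side $r\ge r_*$, then
\begin{equation}\label{LYsum}
 \sum_{w\in U}\bE_D\big[e^{\lambda\Delta(\Cl(w))}-1\big]\le C\lambda\chi_r(\log j)^2 .
\end{equation}

\begin{lemma}\label{lem:QV}
Let $R$ be regular, let $B\subset U$ be a cube of side $\rho\ge r_*$, and let $x\in B$. In any environment,
\[
 \sum_{w\in U}\bE_D\nabla_w(x,B)^2\le j^{-20\alpha}\chi_\rho^3 .
\]
\end{lemma}

\begin{proof}
We apply \eqref{SL} to one factor and then use \eqref{two}. The sum is at most
\begin{equation}\label{diagram}
 \sum_{w\in U}\sum_{y\in B}\sum_{w'}G(x,w')G(w',B)G(w,w')\,|U_4^D(w,w',x,y)| .
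\end{equation}
By Appendix~\ref{app}, the terms in which two of $w,w',x,y$ are within distance $\sqrt\rho$ contribute $O(j^3H^2\rho^5)$, which is $\ngl\chi_\rho^3$. For the other terms we use \eqref{small}, with $v$ the centre of the tree. The sum over $w$ is
\[
 \sum_{w\in U}G(w,w')G(w,v)\le C\log H+C\log\big(2+\rho/(1+|w'-v|)\big).
\]
What remains is the triangle $G(x,w')G(w',v)G(v,x)$, with weights $G(w',B)G(v,B)$ bounded by \eqref{pot}.

Lines longer than $R/H^2$ obey $G(u)\le CZ|u|^{-2}$, and the corresponding integral converges at both small and large distances. This part of the sum is at most $CZ^3\rho^2\chi_\rho^2(\log j)^2$. Triangles with a shorter line contribute at most $Cj^2(R/H^2)^2\chi_\rho^2$. After multiplication by $Cj^{-30\alpha}Z^{-2}$, the total is at most $Cj^{-30\alpha}(\log j)^2\chi_\rho^3$.
\end{proof}

\subsection{Concentration}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
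Let $\mathcal M$ be the martingale in \eqref{flow}. For a continuous adapted process $0\le\tilde g_r\le1_B$, let $N_r=\int_s^rd\mathcal M_u\,\tilde g_u$. All jumps of $N_r(x)$ are downward. By Lemma~\ref{lem:QV}, its predictable quadratic variation is at most $j^{-19\alpha}\chi_\rho^2$. The inequality $e^{-u}-1+u\le u^2/2$ for $u\ge0$ gives an exponential supermartingale, and hence
\begin{equation}\label{Nup}
 \mathbb P\big(\sup_rN_r(x)>j^{-3\alpha}\chi_\rho\big)\le e^{-j^\alpha}\qquad(x\in B).
\end{equation}

Next let $\bar N_r=(\chi_\rho\rho^4)^{-1}\sum_{x\in B}N_r(x)$. Its jumps are at most $\Delta$ in size, with $\Delta$ as in Lemma~\ref{lem:LY} for $F=B$. For $\lambda'=j^{4\alpha}$ and $u\ge0$,
\[
 e^{\lambda'u}-1-\lambda'u\le(\lambda'/\lambda)^2(e^{\lambda u}-1).
\]
By \eqref{LYsum}, the exponential compensator of $-\lambda'\bar N$ is at most $Cj^{-\alpha}(\log j)^2\le1$. Therefore, w.h.p., $\inf_r\bar N_r\ge-j^{-3\alpha}$.

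Deterministically, $N_r(x)\le\tau\sum_{z\in U}G(x,z)G(z,B)\le j^C\chi_\rho$. By \eqref{Nup} and Markov's inequality, w.h.p.\ the event in \eqref{Nup} occurs for at most a fraction $H^{-1}$ of the points $x\in B$. Since $|N|=2N_+-N$, we conclude that w.h.p.
\begin{equation}\label{NL1}
 \sup_r\rho^{-4}\sum_{x\in B}|N_r(x)|\le Cj^{-3\alpha}\chi_\rho .
\end{equation}

The process $g$ of the proposition obeys $0\le g_r\le Cj^\alpha1_B/\chi_\rho$. By \eqref{flow} and the product rule,
\[
 e_r=\int_s^rd\mathcal M_u\,g_u-\int_s^rA_u1_E(m_u-\bar m)_+\,du .
\]
So (i) follows from \eqref{Nup}. By (i) and \eqref{edef}, w.h.p.\ $m_u\le\bar m$ at all times, outside a fraction $H^{-1}$ of $B$. Since $m_u\le Cj^\alpha$ everywhere, the second integral has negligible average over $B$. Now (ii) follows from \eqref{NL1}.
\end{proof}

\subsection{Two consequences}

\begin{lemma}\label{lem:good}
Let $D$ be good at $(w,R)$ and let $0<\kappa\le\alpha/2$. Sprinkle $U$ at intensity at most $s\le j^{20}/R^2$. If $r\le R$ and $s\chi_r\le Cj^{-2\kappa}$, then w.h.p.\ the resulting environment is $\kappa$-good up to scale $r$.
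\end{lemma}

\begin{proof}
Let $Q$ be a cube of side $\rho\in[r_*,Cr]$. The quantity $(G_D-A_s)(Q,Q)/(\chi_\rho\rho^4)$ is the sum of the jumps $\Delta$. By \eqref{LYsum}, its exponential moment of order $\lambda$ is at most $\exp(C\lambda j^{-2\kappa}(\log j)^2)$. So it exceeds $cj^{-\kappa}$ with probability at most $e^{-j^\alpha}$, and a union bound gives \eqref{G1}.

By \eqref{flow}, $\Ex(G_D-A_s)(z,z')\le Csj$. The expected increase of the left-hand side of \eqref{G2} is therefore at most $j^CH^{-2}\chi_{r_*}|U|$. Markov's inequality gives \eqref{G2}.
\end{proof}

\begin{lemma}\label{lem:row}
Let $D$ be good at $(w,R)$. Let $Q$ be a cube of side $r\in[r_*,20R]$ that is sprinkled at intensity at least $s$; other sites may be sprinkled too. Suppose that $Q\cup\{x\}$ lies in a cube $B\subset U$ of side $\rho\le rj^{\alpha/20}$. Then w.h.p.
\[
 A(x,Q)\le C\big(s^{-1}+j^{-\alpha/10}\chi_r\big).
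\]
\end{lemma}

\begin{proof}
By monotonicity, we may assume that only $Q$ is sprinkled and that $s\chi_r\le j^{\alpha/10}$. Let $b=\chi_r/\chi_\rho\ge cj^{-\alpha/10}$. We apply Proposition~\ref{prop:stab} on $[0,s]$, with $\Sigma=E=Q$, $f=1_Q/\chi_\rho$ and $\bar m=Cb$.

By \eqref{reg} and \eqref{G1}, $m_0\ge cb$ outside a fraction $Cj^{-\alpha}$ of $Q$. By (ii) and Fubini's theorem, w.h.p.\ $g_s\ge cbs$ on $Q\setminus F$, for a set $F$ with $|F|\le Cj^{-7\alpha/10}|Q|$. By (i), w.h.p.\ $A_s(x,g_s)\le Cb$. Thus $A_s(x,Q\setminus F)\le C/s$. Finally, $A_s(x,F)\le G(x,F)\le j^{-\alpha/10}\chi_r$ by \eqref{reg}.
\end{proof}

\section{Proof of Proposition~\ref{prop:screen}}

\subsection{Lower bounds in a good environment}

\begin{lemma}\label{lem:WH}
Let $u=G_D(\cdot,y)$, and suppose that $u\ge\theta$ on a subset $E$ of a cube of side $r$. Then, for every $z$,
\[
 u(z)\ge c\,\theta\,G_D(z,E)/\chi_r .
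\]
\end{lemma}

\begin{proof}
Sprinkle at intensity $s\phi$, for a function $\phi\ge0$ and $s\in[0,1]$. By \eqref{flow}, $G_D\ge\int_0^1\Ex A_s\phi A_s\,ds$ and $\Ex(G_D-A_s)\le sG_D\phi G_D$. Since $0\le A_s\le G_D$, it follows that entrywise
\[
 G_D\ge G_D\phi G_D-G_D\phi G_D\phi G_D .
\]
Choose $\phi=\eta\theta1_E/(u\chi_r)\le\eta1_E/\chi_r$. By \eqref{pot}, $G_D\phi u\le C\eta\theta$. Therefore $u(z)\ge\eta\theta(1-C\eta)G_D(z,E)/\chi_r$, and we take $\eta$ small.
\end{proof}

\begin{lemma}\label{lem:LB}
Let $D$ be $\kappa$-good up to scale $r$, where $Rj^{-10}\le r\le R$. If $z,v\in B_{2R}(w)\setminus X(D)$ and $|z-v|\le2r$, then
\[
 G_D(z,v)\ge j^{-o(1)}\chi_r/r^4 .
\]
\end{lemma}

\begin{proof}
Choose scales $r=r_0>r_1>\dots>r_m=r_*$ with consecutive ratios between $j^{\kappa/20}$ and $j^{\kappa/10}$. Then $m\le C\sqrt{\log j}$. Call a point $x$ \emph{$i$-fine} if $G_D(x,B_{r_i}(x))\ge\frac12\chi_{r_i}$. By \eqref{G1}, at most $Cj^{-\kappa}r_i^4=o(r_{i+1}^4)$ points of $B_{r_i}(z)$ fail to be $i$-fine. The point $z$ is $m$-fine, because $z\notin X(D)$.

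Fix a small constant $\epsilon_0$, and let $u=G_D(\cdot,y)$. Suppose that $u\ge\theta$ at all but $\epsilon_0r_i^4$ points of $B_{2r_i}(z)$, and let $x\in B_{r_i}(z)$ be $i$-fine. By the last bound of \eqref{reg}, the set $E=\{u\ge\theta\}\cap B_{r_i}(x)$ has $G_D(x,E)\ge\frac14\chi_{r_i}$. Lemma~\ref{lem:WH} gives $u(x)\ge c\theta$. Hence the supposition holds at scale $r_{i+1}$, with $c\theta$ in place of $\theta$. By iteration, if it holds for $i=1$ then $u(z)\ge c^m\theta=j^{-o(1)}\theta$. The same statement holds with $v$ in place of $z$.

By \eqref{G1} and \eqref{reg}, $G_D\ge c\chi_r/r^4$ at all but $Cj^{-\kappa}r^8=o(r_1^8)$ pairs in $B_{2r_1}(z)\times B_{2r_1}(v)$. So the supposition holds for $G_D(\cdot,y)$, for all but $o(r_1^4)$ points $y\in B_{2r_1}(v)$. For these $y$ we obtain $G_D(z,y)\ge j^{-o(1)}\chi_r/r^4$. A second application, at $v$ and with $u=G_D(\cdot,z)$, completes the proof.
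\end{proof}

\subsection{Growth of the test function}

Fix $\delta$, and let $D$ be good at $(w,R)$. We set
\[
 \mu=\frac\alpha{200},\quad\nu=\min\Big\{\frac\delta3,\frac\mu{10}\Big\},\quad\kappa=\frac{\nu\mu}{200},\quad I=\Big\lceil\frac{13}\mu\Big\rceil,\qquad
 M=j^\mu,\quad n=\lfloor j^\nu\rfloor,\quad K=j^\kappa .
\]
Let $h$ be the largest power of two with $10nh\log j\le R$, and let
\[
 t=1/\chi_h,\qquad T=M^It .
\]
Then $t\le j^\delta/\chi_R$ and $j^{12}/h^2\le T\le j^{16}/R^2$.

Let $x\in B_{R/2}(w)$, and pave $\Z^4$ by dyadic cubes of side $h$. The cubes at distance $2,3,\dots,n+1$ from the one containing $x$, in units of cubes, form $n$ disjoint shells. These shells lie in $B_{(n+3)h}(x)\subset B_R(w)$. Let $\Sigma$ be one of them.

Sprinkle $B_R(w)$ at intensity $t$, and then continue on $\Sigma$ alone during $[t,T]$. Define
\begin{equation}\label{gdef}
 g_t=t1_\Sigma,\qquad\partial_rg_r=1_\Sigma A_rg_r .
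\end{equation}
By \eqref{flow}, $A_rg_r$ is a martingale.

\begin{lemma}\label{lem:growth}
W.h.p., $g_r(z)\ge n^{-1/3}r$ for all $r\in[t,T]$ and all $z\in\Sigma\setminus X(D_T)$.
\end{lemma}

\begin{proof}
Let $\ell(s)$ be the largest power of two with $s\chi_{\ell(s)}\le K^{-2}$. Then $s\chi_{\ell(s)}\asymp K^{-2}$, and $Rj^{-9}\le\ell(s)\le h$ for $s\in[t/4,T]$. By Lemma~\ref{lem:good} at dyadic times and monotonicity, we may assume that $D_r$ is $\kappa$-good up to scale $\ell(r/2)$ for all $r\in[t,T]$. The set $X=X(D_T)$ contains each $X(D_r)$, and it occupies a negligible fraction of every cube of side at least $Rj^{-9}$.

Say that $\mathsf H(s,\theta)$ holds if $g_s\ge\theta s$ on at least half of every dyadic cube in $\Sigma$ of side $\ell(s)$. By definition, $\mathsf H(t,1)$ holds. We claim that, for $s=M^it$ with $i<I$, w.h.p.
\begin{equation}\label{claim}
 \mathsf H(s,\theta)\ \Longrightarrow\ \mathsf H(r,K^{-4}\theta)\quad\text{for all }r\in[2s,Ms].
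\end{equation}

The claim implies the lemma. Indeed, for every $r\in[t,T]$ it shows that $g_r\ge K^{-4I}r$ on half of every dyadic cube of some side between $\ell(r)$ and $\ell(r/2)$. Lemma~\ref{lem:LB} then gives $A_rg_r\ge K^{-4I-3}$ on $\Sigma\setminus X$. We integrate \eqref{gdef} and use $K^{4I+3}\le n^{1/3}$.

\smallskip\noindent\emph{A local comparison process.}
To prove \eqref{claim}, let $\ell=\ell(s)$ and fix a dyadic cube $Q\subset\Sigma$ of side $\ell$. Let $E_0=Q\cap\{g_s\ge\theta s\}$, and let $E$ be the part of $\Sigma$ within distance $M^2\ell$ of $Q$. Let $B$ be the cube concentric with $Q$ of side $\rho=\min\{M^{10}\ell,10nh\}$. If $\rho=10nh$, then $B\supset\Sigma$. Let $b=\chi_\ell/\chi_\rho\ge cM^{-20}$, and note that $M^{20}=j^{\alpha/10}$.

We apply Proposition~\ref{prop:stab} on $[s,Ms]$, conditionally on $\Fc_s$, with $f=1_{E_0}/\chi_\rho$ and $\bar m=Cb$. Denote the resulting processes by $g',m'$. Since $\partial_rg'_r\le1_\Sigma A_rg'_r$ and the kernels are nonnegative,
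\begin{equation}\label{compare}
 g_r\ge\theta s\chi_\rho\,g'_r .
\end{equation}
By Lemma~\ref{lem:LB}, $m'_s\ge b/K$ on $Q\setminus X$.

\smallskip\noindent\emph{The drift term in \eqref{edef}.}
Let $z\in Q$ and $\rho'\ge\ell$. The set $\Sigma\cap B_{\rho'}(z)$ is covered by at most $Cn^4$ dyadic cubes in $\Sigma$ of side comparable to $\min\{\rho',h\}$. By Lemma~\ref{lem:row} and Markov's inequality, w.h.p.\ all but a negligible fraction of the points $z\in Q$ obey
\begin{equation}\label{rows}
 A_s(z,\Sigma\cap B_{\rho'}(z))\le Cn^4\big(s^{-1}+M^{-20}\chi_{\rho'}\big)\qquad\text{for all }\rho'\ge\ell .
\end{equation}
Fix such a $z$. We bound the drift at $z$ using $A_u\le A_s$, and we split $\Sigma\setminus E$ into two parts.

On $(\Sigma\cap B)\setminus E$, \eqref{pot} gives $m'_s\le CbM^{-4}$. By Proposition~\ref{prop:stab}(i), w.h.p.\ $m'_u\le CbM^{-4}$ there at all times, outside a set of negligible density. By \eqref{reg}, that set makes a negligible contribution. By \eqref{rows}, $A_s(z,\Sigma\cap B)\le Cn^4/s$. So this part contributes at most $Cn^4M^{-3}b$.

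If $\Sigma\setminus B$ is nonempty, then $\rho=M^{10}\ell$. At distance of order $\rho'\ge\rho$ from $z$, we use
\[
 m'_u\le CZ\rho'^{-2}\|g'_u\|_1,\qquad\|g'_u\|_1\le CM^9b\,\ell^4/\chi_\ell .
\]
For such $\rho'$, the right-hand side of \eqref{rows} is at most $Cn^4K^2M^{-20}\chi_{\rho'}$. The time interval has length at most $MK^{-2}/\chi_\ell$, and there are $O(\log j)$ dyadic values of $\rho'$. So this part contributes at most $Cn^4M^{-10}b\log j$.

Since $n\le M^{1/10}$, the drift at $z$ is at most $M^{-2}b$ in total.

\smallskip\noindent\emph{Conclusion.}
Let $Q'\subset Q$ be a dyadic cube of side $\ell(Ms)\asymp M^{-1/2}\ell$. By Proposition~\ref{prop:stab}(ii), the average of $|e_u|$ over $Q'$ is at most $Cj^{-\alpha}M^{42}\le M^{-2}b$. Since $K\le M^{1/10}$, at each time $u$ we have $m'_u\ge b/(2K)$ on at least nine tenths of $Q'$. By Fubini's theorem, $g'_r\ge b(r-s)/(4K)$ on at least half of $Q'$. With \eqref{compare} and $s\chi_\rho b\asymp K^{-2}$, this gives $g_r\ge cK^{-3}\theta r$ on that half, for $r\ge2s$. A union bound over the at most $j^C$ cubes $Q$ proves \eqref{claim}.
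\end{proof}

\subsection{The contraction}

\begin{proof}[Proof of Proposition~\ref{prop:screen}]
By monotonicity, it suffices to use the intensity $t=1/\chi_h$. Let $x$ and $\Sigma$ be as above, and let $|y-w|\ge2R$. By \eqref{flow} on $[t,T]$, and since $A_r(z,y)\le A_t(z,y)$,
\begin{equation}\label{charge}
 A_t(x,y)\le\Ex[A_T(x,y)\,|\,\Fc_t]+\sum_{z\in\Sigma}\Big(\int_t^T\Ex[A_r(x,z)\,|\,\Fc_t]\,dr\Big)A_t(z,y).
\end{equation}
By Lemma~\ref{lem:dilute}(ii), the first term has mean $\ngl\bar G(w,y)$.

In the second term, we split $A_r(x,z)$ according to whether $g_r(z)\ge n^{-1/3}r$. The integral is at most $TG(x,z)\le j^CR^{-4}$. So, by Lemma~\ref{lem:growth} and the bound on $|X(D_T)|$, the part with $g_r(z)<n^{-1/3}r$ contributes a term of mean $\ngl\bar G(w,y)$. Call the other part $\pi^\Sigma(x,z)$. By the martingale property of $A_rg_r$,
\[
 \sum_z\pi^\Sigma(x,z)\le n^{1/3}\int_t^T\Ex[A_r(x,g_r)\,|\,\Fc_t]\,\frac{dr}r=n^{1/3}\log(T/t)\;tA_t(x,\Sigma).
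\]

Now average \eqref{charge} over the $n$ shells. By Lemma~\ref{lem:row}, w.h.p.\ $tA_t(x,B_{(n+3)h}(x))\le C$. When this fails, we absorb all of $A_t(x,y)$ into the error term. The result is an inequality
\[
 A_t(x,y)\le\sum_z\pi(x,z)A_t(z,y)+\mathrm{err}(x),\qquad x\in B_{R/2}(w),
\]
where $\pi(x,\cdot)$ is supported in $B_{(n+3)h}(x)$ and
\[
 \sum_z\pi(x,z)\le n^{-1/2},\qquad\pi(x,z)\le j^CR^{-4},\qquad\Ex\,\mathrm{err}(x)\le\ngl\bar G(w,y).
\]
We iterate it $k=\lceil\log j\rceil$ times, starting from $x=w$. All points visited lie in $B_{R/2}(w)$, and every positive power of $\pi$ is bounded by $j^CR^{-4}$. Therefore
\[
 A_t(w,y)\le Cn^{-k/2}\bar G(w,y)+\mathrm{err}(w)+kj^CR^{-4}\sum_{x\in B_{R/2}(w)}\mathrm{err}(x).
\]
Since $n^{-k/2}$ is negligible, this proves \eqref{screen}. Finally, \eqref{flow} gives
\[
 G_D(w,y)\le\Ex A_t(w,y)+t\sum_{z\in B_R(w)}G_D(w,z)G(z,y),
\]
and \eqref{UH} follows.
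\end{proof}

\section{Proof of Proposition~\ref{prop:second}}\label{sec:second}

Let $\varepsilon=\beta_c-\beta$. We cover $[0,t]$ by $[0,\varepsilon]$ and the intervals $[2^k\varepsilon,2^{k+1}\varepsilon]$. Fix one such interval $[s_0,s_1]$, and in this section set
\[
 L=s_1^{-1/2},\qquad j=\log L,\qquad\ell=Lj^{-10},\qquad L_+=Lj^4,\qquad\hat Z=Z_\ell .
\]
We prove that
\begin{equation}\label{goal}
 \int_{s_0}^{s_1}\Qc(s)\,ds\le j^{-3/2}\hat Z^2 .
\end{equation}
The proposition follows by summation over the intervals, using \eqref{Zb}.

Let $s\in[s_0,s_1]$, so that $s+\varepsilon\asymp L^{-2}$. Let $S=D_s$, and let $\Cl=\Cl(0)$ have law $\bP_S$. In this section $\Ex$ includes the average over $\Cl$.

\subsection{Preliminaries}

By Lemma~\ref{lem:dilute}(i) and \eqref{decay},
\begin{equation}\label{range}
 \Ex A_s(x,y)\le Ce^{-c|x-y|/(Lj)} .
\end{equation}
In the definition of $\Qc(s)$, we may therefore assume that $x,y$ and all of $\Cl$ lie in $B_{L_+}$. Indeed, by \eqref{SL} and \eqref{tri}, the other terms are bounded by
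\[
 2\sum_{v,w,x,y}\Ex\big[A_s(0,v)A_s(v,w)A_s(w,0)A_s(w,x)A_s(x,y)A_s(y,w)\big],
\]
with the sum restricted to $r=\max\{|v|,|w|,|x|,|y|\}>L_+$. One factor joins points at distance at least $r/2$, and the others are at most $1$. So the sum is $O(e^{-j^2})$.

By Lebowitz' inequality, \eqref{flow}, Lemma~\ref{lem:dilute}(i) and \eqref{decay}, we have pointwise $\partial_\beta G_\beta\le C\log\varepsilon^{-1}$ and $-\partial_s\bar A_s\le C\log(s+\varepsilon)^{-1}$. Integration gives
\begin{equation}\label{close}
 \Ex(G-A_s)(z,z')\le CjL^{-2}.
\end{equation}

By \eqref{pigeon}, there is a set $\mathcal R$ of at least $j^{0.85}$ regular scales for which the intervals $[R/H^2,R\log j]$ are disjoint and lie in $[Le^{-j^{0.9}},Le^{-\sqrt j}]$. By \eqref{close} and Markov's inequality, for each $w$ and each $R\in\mathcal R$, w.h.p.\ $S$ is $2\alpha$-good up to scale $R$ at $w$.

\subsection{Admissible backbones}

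Fix $\delta=1/100$. Let $y\in B_{L_+}$, and let $\gamma\in\Gamma_y(\Cl)$ be a backbone in $S$ whose endpoint $w=w_\gamma$ obeys $\ell<|w|\le L_+$. Let $D'=S\setminus\bar\gamma$. For $R\in\mathcal R$, let $X_R=X(D')\cup B_{R/H}(w)$, where $X(D')$ is the exceptional set at $(w,R)$. We call $\gamma$ \emph{admissible} if, for every $R\in\mathcal R$:
\begin{itemize}
\item[(a)] $D'$ is good at $(w,R)$;
\item[(b)] $|\Cl\cap B_R(w)|\ge j^{-\delta}\chi_R$;
\item[(c)] $|\Cl\cap X_R|\le\frac12j^{-\delta}\chi_R$.
\end{itemize}

\begin{lemma}\label{lem:adm}
The total weight of the backbones that are not admissible obeys
\[
 \Ex\sum_{y\in B_{L_+}}\ \sum_{\gamma\text{ not admissible}}\wt_S(\gamma)\le\ngl L^2 .
\]
\end{lemma}

\begin{proof}
We may fix $R$, and we enlarge $\Gamma_y(\Cl)$ to the set of all backbones from $y$ to points $w\in\Cl$. Since $\sum_yG(y,w)\le CL_+^2$ and $\sum_{|w|\le L_+}\bar G(w)^2\le Cj$, the total weight of all these backbones is at most $j^CL^2$, for any $S$. We may therefore assume that $S$ is $2\alpha$-good at $(w,R)$.

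(a) Given $S$, the probability that $w\in\Cl$ is at most $C\bar G(w)^2$. This bound is constant, up to a factor $C$, on cubes of side $CR$. The vertices of $\gamma$ lie in the cluster $\Cl(y)$ of a pair of currents with law $\bP_S^{yw,\emptyset}$, so $G_S-G_{D'}\le\nabla_{\Cl(y)}$.

For \eqref{G1}, let $Q$ be one of the test cubes near $w$, and let $w$ range over a cube $Q'$ of the same side. We apply \eqref{LY2} with $F=Q\cup Q'$. The weight of the event $\Delta(\Cl(y))>j^{-2\alpha}$, summed over $w\in Q'$ and over $y$, is at most $Ce^{-j^{8\alpha}}L_+^2|Q'|$. We then sum over a paving by cubes $Q'$, and over at most $H^C$ cubes $Q$ for each $Q'$.

For \eqref{G2}, the bound \eqref{SL} gives
\[
 \sum_{z\in U}\nabla_{\Cl(y)}(z,B_{r_*}(z))\le Cjr_*^4\sum_{v\in\Cl(y)}(1+|v-w|/R)^{-4}.
\]
The event $v\in\Cl(y)$ has weight $G_S(y,v)G_S(v,w)$. So the weighted sum over $y$ of the above quantity is at most $Cjr_*^4R^2L_+^2$. By Markov's inequality, the failure of \eqref{G2} has weight at most $j^CH^{-1}L_+^2$ for each $w$.

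(b) Sprinkle $B_R(w)$ further, at intensity $j^\delta/\chi_R$, starting from $S$. Call the new kernel $A'$. A cluster that violates (b) survives with probability at least $e^{-1}$. Hence, by \eqref{screen},
\[
 \bP_S\big(w\in\Cl,\ \text{(b) fails}\big)\le e\,\Ex[A'(w,0)^2\,|\,S]\le\ngl\bar G(w)^2 .
\]

(c) Fix $S$ and $\gamma$ such that (a) holds. Then $X_R$ is determined, and $|X_R|\le CH^{-1}R^4$. By \eqref{tri} and \eqref{reg},
\[
 \bE_S\big[|\Cl\cap X_R|;\,w\in\Cl\big]\le C\bar G(w)^2G(w,X_R)\le CH^{-1/2}\chi_R\bar G(w)^2 .
\]
Markov's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:cap}
Let $q=j^{-0.81}\hat Z^{-2}$. If $\gamma$ is admissible and $|x-w|>\ell$, then
\[
 G_{D'}(w,x)\le q\sum_{z\in\Cl}\bar G(z,x)\,G_{D'}(w,z)+\ngl\bar G(w,x).
\]
\end{lemma}

\begin{proof}
Let $u=G_{D'}(w,\cdot)$, let $R\in\mathcal R$, and let $B=B_R(w)$. Let $z\in B\setminus X_R$. By Lemmas~\ref{lem:WH} and~\ref{lem:LB}, for every $\theta>0$,
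\[
 u(z)\ge j^{-o(1)}\,\theta\,R^{-4}\,\big|\{v\in B\setminus X_R:u(v)\ge\theta\}\big| .
\]
On $B\setminus X_R$ we have $u\le CH^2\chi_RR^{-4}$. We sum the last display over the $O(\log H)$ dyadic values of $\theta$ between this bound and $H^{-1}\chi_RR^{-4}$. Since also $G(w,X_R)\le\ngl\chi_R$, we obtain
\[
 \sum_{v\in B}u(v)\le j^{o(1)}R^4u(z)+\ngl\chi_R .
\]
With $\psi=u(x)/\bar G(w,x)$, the bound \eqref{UH} now gives $u(z)\ge j^{-2\delta}\chi_RR^{-4}(\psi-\ngl)$.

By (b) and (c), this applies to at least $\frac12j^{-\delta}\chi_R$ points $z\in\Cl$. These points are distinct for distinct $R$, and $Z_R\ge c\hat Z$. Summation over $R$ gives
\[
 \sum_{z\in\Cl\cap B_{\ell/2}(w)}u(z)\ge cj^{0.85-3\delta}\hat Z^2(\psi-\ngl).
\]
For these $z$ we have $\bar G(w,x)\le C\bar G(z,x)$, and the lemma follows.
\end{proof}

\subsection{The quadratic variation}

We now estimate $\nabla=\nabla_\Cl$ by \eqref{bb1}. To the admissible backbones with $|x-w|>\ell$ we apply Lemma~\ref{lem:cap}, followed by \eqref{bb2}. This gives $\nabla\le\nabla'+\nabla''+\mathrm{Err}$, where
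\[
 \nabla'(x,y)=q\sum_{z\in\Cl}\bar G(x,z)G(z,y),\qquad
 \nabla''(x,y)=\sum_{w\in\Cl\cap B_\ell}G(x,w)G(w,y),
\]
\[
 \mathrm{Err}(x,y)=\sum_{\gamma\text{ not admissible}}\wt_S(\gamma)G(w_\gamma,x)
 +\sum_{w\in\Cl}\big(1_{|w-x|\le\ell}+\ngl\big)C\bar G(x,w)G(w,y).
\]
Since $\nabla\le G$, we have $\nabla^2\le(\nabla'+\nabla'')^2+2G\,\mathrm{Err}$ pointwise.

Let $\Theta(z,z')=\sum_{x\in B_{L_+}}\bar G(x,z)\bar G(x,z')$. By \eqref{Zb}, $\Theta\le Cj$ always, and $\Theta(z,z')\le C\hat Z^2\log j$ when $|z-z'|>\ell$. By Lemma~\ref{lem:adm} and $\Ex|\Cl\cap B_{L_+}|\le Cj$,
\[
 \Ex\sum_{x,y}G(x,y)\,\mathrm{Err}(x,y)\le\ngl L^2+Cj^2\ell^2 .
\]
By \eqref{tri}, the expected number of pairs of points of $\Cl\cap B_{L_+}$ within distance $\ell$ of each other is at most $Cj\ell^2$. Hence $\Ex\sum_{x,y}\nabla''(x,y)^2\le Cj^3\ell^2$. The same pairs contribute at most $Cq^2j^3\ell^2\le j^6\ell^2$ to $\Ex\sum_{x,y}\nabla'(x,y)^2$. For the remaining pairs we use the second bound on $\Theta$. Altogether,
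\begin{equation}\label{Qbd}
 \Qc(s)\le j^{-1.6}\,\Ex|\Cl|^2+j^{-10}L^2 .
\end{equation}

Let $\Cl_0$ be the cluster of the origin before sprinkling. It survives to time $s$ with conditional probability $e^{-s|\Cl_0|}$, so $\Ex|\Cl|^2=\bE[|\Cl_0|^2e^{-s|\Cl_0|}]$. Therefore
\[
 \int_{s_0}^{s_1}\Ex|\Cl|^2\,ds=\bE\big[|\Cl_0|(e^{-s_0|\Cl_0|}-e^{-s_1|\Cl_0|})\big]
 =\sum_v\Ex\big[A_{s_0}(0,v)^2-A_{s_1}(0,v)^2\big].
\]
By \eqref{close}, the terms with $|v|\le\ell$ contribute at most $Cj\ell^2L^{-2}$. By \eqref{Zb}, those with $\ell<|v|\le L_+$ contribute at most $C\hat Z^2\log j$. By \eqref{range}, the rest are negligible. Since $\hat Z\ge c/j$, this and \eqref{Qbd} prove \eqref{goal}. \qed

\section{Proof of Theorems~\ref{thm:main}--\ref{thm:gff}}\label{sec:final}

In this section $\delta=1/200$. We work in the homogeneous environment $J_e\equiv\beta$. Each statement concerns finitely many scales, and $\beta<\beta_c$ is taken close enough to $\beta_c$ for these scales. In particular, the environment is good at all regular scales considered.

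\subsection{Solution of the Riccati equation}

Sprinkle all of $\Z^4$. Let $a_s(p)\ge0$ and $v_s(p)\ge0$ be the Fourier transforms of the positive semi-definite kernels $\bar A_s$ and $\Ex Y_s^2$. Set
\[
 \Gamma=1/\hat G_\beta,\qquad\Dc_t(p)=\int_0^ta_s(p)v_s(p)\,ds .
\]

\begin{lemma}\label{lem:ric}
For all $t>0$,
\[
 0\le(\Gamma+t)^{-2}-a_t^2\le2\Dc_t,\qquad
 \int_{[-\pi,\pi]^4}\Dc_t(p)\,\frac{dp}{(2\pi)^4}\le\frac12\int_0^t\Qc(s)\,ds .
\]
\end{lemma}

\begin{proof}
By \eqref{riccati}, $\partial_sa_s^2=-2a_s^3-2a_sv_s$. The function $(\Gamma+s)^{-2}$ solves the same equation without the last term, and has the same initial value. The difference of the two solutions is thus nonnegative, and its derivative is at most $2a_sv_s$. This proves the first claim.

For translation-covariant random kernels let $\operatorname{tr}(K)=\Ex K(0,0)$, which is invariant under cyclic permutations. By \eqref{mean} and Dynkin's formula,
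\[
 \partial_s\operatorname{tr}(Y_s^2)=-2\operatorname{tr}(Y_sA_s^2)+\Qc(s).
\]
Since $\Ex Y_s=0$ and $A_s$ is positive semi-definite,
\[
 \operatorname{tr}(Y_sA_s^2)=\operatorname{tr}(\bar A_sY_s^2)+\operatorname{tr}(Y_sA_sY_s)\ge\operatorname{tr}(\bar A_sY_s^2).
\]
We integrate over $s$, using $Y_0=0$, and apply Parseval's formula.
\end{proof}

The next lemma serves to show that no mass is present at the critical point.

\begin{lemma}\label{lem:plateau}
Let $R$ be regular, let $t=j^\delta/\chi_R$, and let $R'=Rj^{10\delta}$. Then $\chi_{R'}\ge cj^{10\delta}/t$.
\end{lemma}

\begin{proof}
Sprinkle the shell $\Sigma'=\{R'<|z|\le R'+5R\}$ at intensity $t$, and call the kernel $A$. Let $\Sigma$ be the middle fifth of $\Sigma'$, let $T=j^{12}/R^2$, and let $|y|\ge4R'$. We apply \eqref{flow} to further sprinkling of $\Sigma$ at intensity $T$. With Lemma~\ref{lem:dilute}(ii) and \eqref{screen}, this gives
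\[
 \Ex A(0,y)\le e^{-j^2}\bar G(y)+T\sum_{z\in\Sigma}G(z)\,\Ex A(z,y)\le\ngl\bar G(y).
\]
By \eqref{flow} again, and letting $\beta\uparrow\beta_c$,
\[
 G(y)\le t\sum_{z\in\Sigma'}G(z)G(z,y)+\ngl\bar G(y).
\]
We sum over $4R'\le|y|\le jR'$. By \eqref{Zb}, the left-hand side sums to at least $\frac12\chi_{jR'}$. It follows that $tG(0,\Sigma')\ge c$. On the other hand, $G(0,\Sigma')\le C\chi_{R'}R/R'$.
\end{proof}

\subsection{Convergence of the field strength}

By \eqref{pigeon}, there are arbitrarily large $i_0$ such that $R_0=2^{i_0}$ obeys $Z_{R_0/H_0^4}\le K_0Z_{R_0}$. Here $H_0$ is the value of $H$ at $j=\log R_0$. Write $Z_*=Z_{R_0}$. By \eqref{Zb}, $Z_r\le CZ_*$ for all $r\ge R_0/H_0^4$.

We prove by induction on $i\ge i_0$ that
\begin{equation}\label{ind}
 Z_r\ge c_\star Z_*\qquad\text{for all }r\le2^i ,
\end{equation}
where $c_\star$ is an absolute constant and $i_0$ is large. For $r\le R_0$ this follows from \eqref{Zb}.

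Suppose that \eqref{ind} holds up to $2^{i-1}$. Set
\[
 j=\log2^i,\qquad R=2^ij^{-2\delta},\qquad t=t_i=j^\delta/\chi_R,\qquad
 \mathcal A_i=\{p:2^{-i-2}\le|p|\le2^{-i}\}.
\]
Then $R$ is regular, with a constant that depends only on $c_\star$. Also $Z_R\asymp Z_*$ and $4^{-i}/Z_*\asymp j^{-5\delta}t$. By Proposition~\ref{prop:second} and Lemma~\ref{lem:ric},
\begin{equation}\label{Dint}
 \int\Dc_{Ct}(p)\,dp\le Cj^{-1/2}Z_*^2 .
\end{equation}

\paragraph{Polynomial approximation.}
By \eqref{fourier}, $\Gamma\le t$ on $\{|p|\le1/R\}$. On this set $(\Gamma+t)^{-2}$ has integral at least $cj^{-2\delta}Z_*^2$. Comparison with \eqref{Dint} and Lemma~\ref{lem:ric} gives $a_t(p)\ge1/(3t)$ for some $p$. Since $\bar A_t(x)\ge0$, it follows that $1/(3t)\le a_t(0)\le1/t$.

By \eqref{screen} and Lemma~\ref{lem:dilute}(i), $\sum_{|x|>2R}\bar A_t(0,x)\le\ngl/t$. Define
\[
 \Pi(p)=\Big(\sum_{|x|\le2R}\bar A_t(0,x)e^{ip\cdot x}\Big)^{-1}-t .
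\]
This function is analytic and bounded by $Ct$ for complex $p$ with $|p|\le c/R$, and it has the symmetries of the lattice. For real $p$ in this range, Lemma~\ref{lem:ric} gives
\begin{equation}\label{Pi}
 -\ngl t\le\Pi(p)-\Gamma(p)\le Ct^3\Dc_t(p)+\ngl t .
\end{equation}

Let $P_i$ be the Taylor polynomial of $\Pi$ of degree $400$. By symmetry,
\[
 P_i(p)=\Pi(0)+\varsigma_i\|p\|^2+(\text{terms of degree at least four}).
\]
By Cauchy's estimates, on $\mathcal A_i$ we have $|\Pi-P_i|\le j^{-3}t$, and the terms of degree at least four are $O(j^{-8\delta}t)$. Hence
\begin{equation}\label{approx}
 \frac1{|\mathcal A_i|}\int_{\mathcal A_i}|\Gamma-P_i|\,dp\le\eta_i\,\frac{4^{-i}}{Z_*},\qquad
 \eta_i=Cj^{15\delta}Z_*^{-2}\int_{\mathcal A_i}\Dc_{t_i}\,dp+j^{-2}.
\end{equation}

\paragraph{The constant term.}
By \eqref{Pi}, $\Pi(0)\ge-\ngl t$. For an upper bound, we average \eqref{Pi} over $|p|\le1/R'$, with $R'$ as in Lemma~\ref{lem:plateau}. On this set $\Gamma\le Cj^{-10\delta}t$, by that lemma and \eqref{fourier}, and $|\Pi(p)-\Pi(0)|\le Cj^{-20\delta}t$. By \eqref{Dint}, the average of $t^3\Dc_t$ is at most $Cj^{42\delta-1/2}t$. So $|\Pi(0)|\le Cj^{-10\delta}t$. With \eqref{approx} and \eqref{Dint}, this gives
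\begin{equation}\label{quad}
 \frac1{|\mathcal A_i|}\int_{\mathcal A_i}\big|\Gamma(p)-\varsigma_i\|p\|^2\big|\,dp\le Cj^{-3\delta}\,\frac{4^{-i}}{Z_*}.
\end{equation}

\paragraph{Summation over scales.}
The same estimates hold at every index between $i_0$ and $i$. The annuli $\mathcal A_k$ and $\mathcal A_{k+1}$ overlap, and all norms on polynomials of degree $400$ are equivalent. So \eqref{approx} implies that
\[
 |\varsigma_{k+1}-\varsigma_k|\le C(\eta_k+\eta_{k+1})/Z_* .
\]
For $k\le k'\le2k$ we have $t_{k'}\le Ct_k$. Also, $\Dc_t$ increases with $t$, and the annuli have bounded overlap. By \eqref{Dint}, the sum of $\eta_{k'}$ over this range is at most $Ck^{15\delta-1/2}+C/k\le Ck^{-1/3}$. Therefore
\begin{equation}\label{cauchy}
 |\varsigma_{k'}-\varsigma_k|\le Ck^{-1/3}/Z_*\qquad(i_0\le k\le k'\le i).
\end{equation}

By \eqref{fourier} and \eqref{quad}, $\varsigma_{i_0}\le C_1/Z_*$ with $C_1$ absolute. The constants in \eqref{quad}--\eqref{cauchy} depend on $c_\star$, but they multiply negative powers of $i_0$. So, for $i_0$ large, $\varsigma_i\le2C_1/Z_*$. By \eqref{quad}, $\hat G_\beta\ge cZ_*4^i$ on half of $\mathcal A_i$, with $c$ absolute. The Fej\'er kernel of order $2^i$ is nonnegative, and it is at least $c2^{4i}$ on $\mathcal A_i$. Hence $\chi_{2^i}\ge cZ_*4^i$. This gives \eqref{ind} with an absolute constant $c_\star$, and advances the induction.

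\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The estimates \eqref{quad}--\eqref{cauchy} now hold for every $i$, once $\beta$ is close enough to $\beta_c$. Choose a sequence $\beta\uparrow\beta_c$ along which every $\varsigma_i$ converges. By \eqref{cauchy}, these limits converge as $i\to\infty$ to some finite $\varsigma$. The infrared bound $\hat G_\beta(p)\le C\|p\|^{-2}$ and \eqref{quad} show that $\varsigma>0$.

Let $\varphi\in C_c^\infty(\R^4)$. We write $r^{-2}\sum_xG_\beta(x)\varphi(x/r)$ as a Fourier integral, let $\beta\uparrow\beta_c$, and then let $r\to\infty$. By \eqref{quad}, the function $r^{-2}\hat G_\beta(k/r)$ converges to $1/(\varsigma\|k\|^2)$ locally in measure, and it is dominated by $C\|k\|^{-2}$. Thus
\begin{equation}\label{weak}
 r^{-2}\sum_xG(x)\varphi(x/r)\longrightarrow A\int_{\R^4}\frac{\varphi(x)}{\|x\|^2}\,dx,\qquad A=\frac1{4\pi^2\varsigma}.
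\end{equation}

It remains to remove the averaging. By symmetry, let $x_k\ge0$ for all $k$ and $x_1=|x|$. By the Messager--Miracle-Sol\'e inequalities, on $B_{|x|/10}(x)$ the function $G$ is non-increasing in the directions $e_k$ for which $x_k\ge x_1/2$. It is also non-increasing in the directions $e_1\pm e_k$ for which $x_k<x_1/2$. Sums of these vectors give all lattice points of a cone with nonempty interior, and there are finitely many such cones.

So, for small $\eta>0$, $G(x)$ lies between averages of $G$ over two balls of radius $c\eta|x|$, each within distance $\eta|x|$ of $x$. We apply \eqref{weak} to these averages, along subsequences on which $x/|x|$ converges, and then let $\eta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gff}]
By Theorem~\ref{thm:main}, the variance of $L^{-3}\sum_xf(x/L)\sigma_x$ converges to the stated limit, and the variance $\Sigma_L$ of $\sum_{x\in B_L}\sigma_x$ is asymptotic to a positive multiple of $L^6$. Let $T=\Sigma_L^{-1/2}\sum_xf(x/L)\sigma_x$. By \cite[Proposition~1.4]{ADC},
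\[
 \big\langle\exp\big(zT-\tfrac12z^2\langle T^2\rangle\big)\big\rangle_{\beta_c}\longrightarrow1\qquad(z\in\R).
\]
This gives convergence in law for each $f$. Joint convergence follows by linearity in $f$.
\end{proof}

\appendix
\section{Close points in the diagram \eqref{diagram}}\label{app}

Let $\mathsf g(x)=(1+|x|)^{-2}$ and $\ell=\sqrt\rho$. We use $|U_4^D|\le2\Tree$ and $G\le C\mathsf g$. Up to a constant, the summand of \eqref{diagram} is then at most
\[
 \sum_v\mathsf g(x-w')\,G(w',B)\,\mathsf g(w-w')\,\mathsf g(w-v)\,\mathsf g(w'-v)\,\mathsf g(x-v)\,\mathsf g(v-y).
\]
The sum of $\mathsf g(v-y)$ over $y\in B$ is at most $C\rho^2$. It is at most $C\ell^2$ if $y$ is confined to a ball of radius $\ell$. For $x,w\in U$, we have the elementary convolution bounds
\begin{align*}
 \sum_v\mathsf g(w-v)\mathsf g(w'-v)\mathsf g(x-v)&\le Cj\,\mathsf g(w-x),\\
 \sum_{w'}\mathsf g(x-w')\mathsf g(w-w')G(w',B)&\le Cj\rho^2,\\
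 \sum_{w':|w'-w|\le\ell}\mathsf g(x-w')\mathsf g(w-w')&\le Cj\ell^2\mathsf g(w-x).
\end{align*}
We sum over $y$ and then over $v$, and we distinguish four cases.

If $y$ is within distance $\ell$ of $x$, $w$ or $w'$, we next sum over $w'$ and then over $w\in U$. The result is at most $Cj^2\ell^2\rho^2R^2$.

If $|w-x|\le\ell$, the same order of summation gives $Cj^2\rho^4\ell^2$.

If $|w'-x|\le\ell$, we use $G(w',B)\le C\rho^2$ and sum over $w$ before $w'$. This gives $Cj^2\rho^4\ell^2$.

If $|w-w'|\le\ell$, we use $G(w',B)\le C\rho^2$, the third convolution bound, and $\sum_{w\in U}\mathsf g(w-x)^2\le Cj$. This gives $Cj^3\rho^4\ell^2$.

Since $R\le H\rho$, the total is $O(j^3H^2\rho^5)$.

\end{document}
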